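# On Admissibility, Recurrence and Global-local Shrinkage Priors for Count Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** A shrinkage prior for counts leaves large signals unshrunk only if its tail is nearly improper, and default hyperpriors are often improper outright. One then needs to know whether the posterior mean can be uniformly improved. The classical answer, due to Brown for Gaussian data and to Johnstone for counts, is that the estimator is admissible exactly when an associated Markov process is recurrent. This has been proved only under side conditions on the estimator. In this paper we determine what holds without them. In every dimension, recurrence at one exposure or sample size implies admissibility at all larger ones, so the criterion is correct for each prior except possibly at one critical value. For several counts, under entropy loss, we assume only that the estimates stay away from zero. For one count and for Gaussian data we assume nothing. At the critical value the criterion can fail, even in dimension one and with standardized shrinkage that grows arbitrarily slowly. This disproves the general equivalence put forward by Brown in 1971. Finally, we show that the failure cannot occur for tail-robust estimators or for the usual global-local priors, and we derive explicit admissibility tests for them.

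**Key words**: Admissibility; Birth-death chain; Generalized Bayes estimator; Poisson distribution; Recurrence; Tail robustness

## 1 Introduction

In disease mapping and crime statistics, one estimates many Poisson rates of which a few may be very large. Global-local priors, introduced for Gaussian data (Carvalho et al., 2010) and adapted to counts by Datta and Dunson (2016), aim to shrink the small counts and spare the large ones. Hamura, Irie and Sugasawa (2019) computed the asymptotic bias of the posterior mean for a large count. They found that it vanishes when the prior of the local scale behaves like the improper density $1/u$, up to a slowly varying factor. Tail robustness therefore leads to the edge of propriety, and default priors on the global scale often lie beyond that edge. There the posterior mean may be inadmissible, and a basic question in choosing a prior is whether it is (Berger et al., 2005).

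The general answer goes back to Brown (1971), who associated a diffusion with each generalized Bayes estimator of a normal mean. He put forward the principle that the estimator is admissible if and only if the diffusion is recurrent. He proved necessity in general, and sufficiency for estimators with bounded risk and in some further cases. Srinivasan (1981) weakened the boundedness assumption. Johnstone (1984, 1986) developed the counterpart for Poisson rates with birth-death chains, again under side conditions. Sufficient conditions for admissibility were given by Brown and Hwang (1982) for smooth priors, and by Eaton (1992, 2001) through Markov chains on the parameter space. To our knowledge, it has not been settled whether the side conditions in the Brown–Johnstone criterion are needed.

Our objective is to settle this question and to apply the answer to global-local priors. The key step is to let the exposure, or sample size, vary while the prior stays fixed. Theorem 1 shows that recurrence at one exposure gives admissibility at every larger exposure, however irregular the prior is and however much it shrinks. Each prior thus has a critical exposure, with admissibility and recurrence above it and inadmissibility and transience below it. In particular, admissibility cannot be lost by collecting more data.

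Theorem 2 shows that the exceptional value is real. We construct a prior whose chain is recurrent and whose posterior mean is dominated. Its standardized shrinkage may grow as slowly as we please. Theorem 3 shows that there is no exception when the bias is bounded above, which covers tail-robust estimators and gamma scale mixtures with arbitrary hyperpriors. Theorem 4 gives the corresponding three statements in Brown's original Gaussian problem.

Section 2 treats general priors for counts, Section 3 global-local priors, and Section 4 Gaussian data. Section 5 describes what remains open. All proofs are in the Supplementary Material.

## 2 Admissibility under count response

### 2.1 Model, loss and the associated chain

Let $y_1,\dots,y_m$ be conditionally independent, with
$$y_i\mid\lambda\sim{\rm Po}(t\lambda_i),\qquad \lambda\in[0,\infty)^m .$$
Here $t>0$ is the exposure, so that $n$ replicates correspond to $t=n$. Known offsets are absorbed into the rates. A *prior* is any Borel measure $\Pi$ on $[0,\infty)^m$, finite or not, that charges $(0,\infty)^m$.

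Write ${\rm Po}(y|\mu)$ for the product Poisson mass function, and put
$$f_t(y)=\int{\rm Po}(y|t\lambda)\,\Pi(d\lambda).$$
Let $\mathcal T$ be the set of $t$ for which $f_t$ is finite everywhere. If it is nonempty, it is a half-line. For $t\in\mathcal T$, the posterior mean is
$$\tilde\lambda_i(y)=\frac{(y_i+1)f_t(y+e_i)}{t\,f_t(y)},$$
where $e_i$ is the $i$th unit vector. It is the generalized Bayes estimator under the entropy loss (Ghosh and Yang, 1988)
$$I(\lambda,d)=\sum_{i=1}^m\Big\{\lambda_i\log\frac{\lambda_i}{d_i}-\lambda_i+d_i\Big\}.$$
For counts, admissibility refers to this loss unless another is named.

The *associated chain* on $\mathbb Z_+^m$ jumps from $y$ to $y+e_i$ at rate $t\tilde\lambda_i(y)$ and to $y-e_i$ at rate $y_i$. Its drift is the bias $t\tilde\lambda-y$ studied in the theory of tail robustness. The chain is reversible with respect to $f_t$, and its energy is
$$\mathcal E_t(j)=\sum_y\sum_{i=1}^m (y_i+1)f_t(y+e_i)\{j(y+e_i)-j(y)\}^2 .$$

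We use standard facts on reversible chains (Lyons and Peres, 2016). The chain is recurrent if and only if there are finitely supported functions $j_n$ with
$$0\le j_n\le1,\qquad j_n\to1\text{ pointwise},\qquad \mathcal E_t(j_n)\to0. \tag{1}$$
For $m=1$, this is equivalent to $\sum_{y\ge1}1/\{yf_t(y)\}=\infty$.

### 2.2 Admissibility of the posterior mean

Our only condition concerns the boundary of the parameter space:
$$\inf_{i,\,y}\tilde\lambda_i(y)>0. \tag{A1}$$
The posterior mean of a single rate is nondecreasing in the count. Hence (A1) always holds when $m=1$ or when $\Pi$ is a product measure.

**Theorem 1.** *Let $\Pi$ be any prior and let $t\in\mathcal T$.*

*(i) If $\tilde\lambda$ is admissible at exposure $t$, then the chain at exposure $t$ is recurrent.*

*(ii) If the chain at exposure $t$ is recurrent, then $\tilde\lambda$ is admissible at every exposure $t'>t$ at which (A1) holds.*

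Part (i) follows the classical argument, and the new content is part (ii). Taking $t^*$ to be the infimum of the recurrent exposures gives the next corollary.

**Corollary 1.** *Suppose that (A1) holds for every $t\in\mathcal T$. There is $t^*\in[0,\infty]$ with the following properties for $t\in\mathcal T$. If $t>t^*$, then $\tilde\lambda$ is admissible and the chain is recurrent. If $t<t^*$, then $\tilde\lambda$ is inadmissible and the chain is transient.*

The difficulty in (ii) is that an arbitrary posterior may put its mass far from the observation, which the classical side conditions rule out. However, prior mass that matters at a large distance must be very heavy. At a slightly smaller exposure it adds a large amount to the energy near that observation, and this amount pays for the distance.

### 2.3 The critical exposure

The next theorem shows that $t'>t$ cannot be replaced by $t'\ge t$.

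**Theorem 2.** *Let $m\ge1$, and let $\omega$ be any positive nondecreasing function tending to infinity. There is a prior with a density, with $\mathcal T=(0,\infty)$ and satisfying (A1) at all exposures, such that at $t=1$:*

*(i) the chain is recurrent;*

*(ii) $\tilde\lambda$ is inadmissible;*

*(iii) $|\tilde\lambda_i(y)-y_i|=o(\omega(y_i)\sqrt{y_i})$ as $y_i\to\infty$.*

*For $m=1$, the generalized Bayes estimator of the same prior under the loss $(d-\lambda)^2/\lambda$ is also inadmissible.*

The last loss is that of Clevenson and Zidek (1975), which Johnstone (1984) used. In our example $\tilde\lambda(y)/y\to1$. Recurrence is therefore unaffected if the weights in the energy are multiplied by $\tilde\lambda(y)/(y+1)$, as is natural for that loss. So the side conditions in Johnstone's theorem cannot be dropped either. By Theorem 1, the posterior mean in Theorem 2 is admissible exactly for $t>1$.

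The marginal in the example has a sequence of narrow dips. It descends into each dip steeply and climbs out much more steeply, so the descents alone make the series $\sum 1/\{yf_1(y)\}$ diverge. A proof of admissibility would need approximating Bayes estimators that decrease along these descents, whereas Bayes estimators are nondecreasing. Lemma S2 turns this obstruction into an explicit dominating estimator.

## 3 Global-local shrinkage priors for count data

### 3.1 Estimators whose bias is bounded above

We set $t=1$ in this section.

**Theorem 3.** *Assume (A1) and*
$$\sup_{i,\,y}\{\tilde\lambda_i(y)-y_i\}<\infty. \tag{A2}$$
*Then $\tilde\lambda$ is admissible if and only if the chain is recurrent.*

Condition (A2) does not limit shrinkage toward zero. It holds for independent priors that are tail-robust, in the sense that $\tilde\lambda_i-y_i\to0$ as $y_i\to\infty$. It also holds for every hierarchical prior of the form
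$$\lambda_i\mid u,\beta\sim{\rm Ga}(\alpha,\beta/u_i)\quad\text{independently}, \tag{2}$$
because then $\tilde\lambda_i=(y_i+\alpha)\,{\rm E}[u_i/(\beta+u_i)\mid y]\le y_i+\alpha$. Here the joint prior of $(u_1,\dots,u_m,\beta)$ is arbitrary. It may be improper, dependent or discrete.

### 3.2 Explicit tests

Hamura et al. (2019) proposed two priors for $u_i$ in (2). One is the inverse gamma prior ${\rm IG}(\gamma,\gamma)$. The other is the extremely heavy-tailed (EH) prior, with density $\gamma(1+u)^{-1}\{1+\log(1+u)\}^{-1-\gamma}$.

**Corollary 2.** *Suppose that the marginal $f_1$ is finite.*

*(i) Assume (A1) and (A2), and let $S(y)=\sum_i\{\tilde\lambda_i(y)-y_i\}$. Then $\tilde\lambda$ is admissible if $S(y)\le1$ outside a finite set. It is inadmissible if $S(y)\ge1+\varepsilon$ outside a finite set, for some $\varepsilon>0$.*

*(ii) Let $\Pi$ be a product of $m$ copies of a prior with finite asymptotic bias $b=\lim_{y\to\infty}\{\tilde\lambda(y)-y\}$. Then $\tilde\lambda$ is admissible if $mb<1$ and inadmissible if $mb>1$. In particular, it is admissible in every dimension if and only if $b\le0$.*

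*(iii) In (2), fix $\alpha$ and $\gamma$, and let the $u_i$ be independent IG or EH variables, independent of $\beta$. Then (A1) holds for every prior on $\beta$, so Theorem 3 applies. For the prior $\beta^{-a-1}d\beta$ with $a>0$, $\tilde\lambda$ is admissible if and only if $a\le1$.*

Part (ii) gives tail robustness a decision-theoretic meaning: zero is the largest asymptotic bias compatible with admissibility in all dimensions. In part (iii), the borderline case is the flat prior on the global scale $1/\beta$.

## 4 Admissibility under Gaussian response

Let $x\sim{\rm N}_m(\theta,I_m/t)$, with squared error loss. For a nonzero Borel measure $\Pi$ on $\mathbb R^m$, define the marginal density $f_t$ and the set $\mathcal T$ as before. The posterior mean is $\tilde\theta=x+t^{-1}\nabla\log f_t$.

Brown's diffusion has generator $\Delta+\nabla\log f_t\cdot\nabla$ and energy $\mathcal E_t(j)=\int\|\nabla j\|^2f_t$. It is recurrent if and only if (1) holds for compactly supported Lipschitz functions, with convergence almost everywhere (Fukushima et al., 2011). For $m=1$, this means that $1/f_t$ has infinite integral over both half-lines. Brown (1971) proved that, for every $\Pi$ and $t\in\mathcal T$, admissibility of $\tilde\theta$ implies recurrence.

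**Theorem 4.** *Let $m\ge1$.*

*(i) For every $\Pi$, recurrence at $t\in\mathcal T$ implies admissibility at every $t'>t$. Hence admissibility and recurrence are equivalent for all $t\in\mathcal T$ with at most one exception.*

*(ii) For every $\omega$ as in Theorem 2, there is a prior with a positive density such that, at $t=1$, the diffusion is recurrent, $\tilde\theta$ is inadmissible, and $\|\tilde\theta(x)-x\|=o(\omega(\|x\|))$ as $\|x\|\to\infty$.*

*(iii) There is no exceptional $t$ if $\Pi(2A)\le C\,\Pi(A)$ for some constant $C$ and all Borel sets $A$. This holds for every mixture, proper or not, of centered normal distributions.*

In (ii), we may take $\omega(s)\le1+s$, and then the risk is $O(1+\omega(2\|\theta\|)^2)$. Thus the bounded risk assumption in Brown's theorem cannot be relaxed to any unbounded rate of growth. Part (iii) covers the horseshoe and all other global-local normal scale mixtures, with arbitrary hyperpriors.

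## 5 Discussion

Admissibility and recurrence have the same threshold in the exposure, and they can disagree only at that threshold. For the hierarchical priors above they never disagree, so admissibility can be decided from the marginal distribution of the data.

Three questions are not answered here. We do not characterize admissibility at the critical exposure for a general prior. We do not know whether (A1) can be removed from Theorem 1 for dependent priors. Finally, we do not treat unweighted squared error for counts, which leads to a different energy.

# Supplementary Material

For nonnegative vectors, write $|y|=\sum_iy_i$ and
$$r(z,y)^2=\sum_i(\sqrt{z_i}-\sqrt{y_i})^2 .$$
The relation $\asymp$ means that the ratio is bounded above and below by positive constants. The inequality $\log s\le s-1$ and Stirling's formula give
$$r(z,y)^2\le I(z,y)\le\sum_i\frac{(z_i-y_i)^2}{y_i},\qquad
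{\rm Po}(y|\mu)\asymp e^{-I(y,\mu)}\prod_i(1+y_i)^{-1/2}. \tag{S1}$$

## S1 Lemmas

The first lemma is used for Theorem 1 and the second for Theorem 2.

**Lemma S1.** *For $c_0,\varepsilon>0$ there is a constant $C$ such that, for all real $y,z\ge0$ and $\mu\ge c_0$,*
$$I(z,\mu)\le(1+\varepsilon)I(y,\mu)+C\{1+r(z,y)\}^6 .$$

**Proof.** Put $s=1+r(z,y)$, $\bar y=\max(y,c_0)$ and $\bar I=I(\bar y,\mu)$. Then $\bar I\le I(y,\mu)$ and $|z-\bar y|\le Cs^2\sqrt{\bar y}$. We have the identity
$$I(z,\mu)=\bar I+I(z,\bar y)+(z-\bar y)\log(\bar y/\mu).$$
The second term is at most $Cs^4$ by (S1).

Let $\phi(a)=a\log a-a+1$. Inspecting $a\to0$, $a\to1$ and $a\to\infty$ shows that $a\log^2a\le C\phi(a)\{1+\phi(a)\}^{1/3}$ for all $a>0$. Since $\bar I=\mu\phi(\bar y/\mu)$ and $\mu\ge c_0$, we obtain $\bar y\log^2(\bar y/\mu)\le C(1+\bar I)^{4/3}$. The third term is thus at most $Cs^2(1+\bar I)^{2/3}$, which is at most $\varepsilon\bar I+C's^6$ by Young's inequality. $\square$

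**Lemma S2.** *Let $m=1$, $t=1$ and $f=f_1$, and suppose that $\tilde\lambda(y)/y\to1$. Put $c(y)=(y+1)f(y+1)$ and $M(y)=y!\,f(y)$. Let $[b_k-2n_k,b_k]$, $k\ge1$, be disjoint intervals of positive integers, and let $J=\bigcup_k[b_k-n_k,b_k-1]$. Suppose that*
$$\sum_{y\notin J}\frac1{c(y)}<\infty,\qquad
\sum_k\log\frac{M(b_k)M(b_k-2n_k)}{M(b_k-n_k)^2}<\infty. \tag{S2}$$
*Then $\tilde\lambda$ is inadmissible. So is the generalized Bayes estimator under the loss $(d-\lambda)^2/\lambda$.*

The lemma places no restriction on $\sum_{y\in J}1/c(y)$, so the chain may be recurrent.

**Proof.** Fix $\lambda\ge0$ and put $H(y)={\rm Po}(y|\lambda)/f(y)$. Then $H(y+1)=H(y)\lambda/\tilde\lambda(y)$. Thus $H$ decays faster than geometrically, and all sums involving it below converge absolutely.

For $y\ge1$, let $V(y)=\log\{\tilde\lambda(y)/\tilde\lambda(y-1)\}\ge0$, which is the centered second difference of $\log M$. We have $H(y+1)H(y-1)=H(y)^2e^{-V(y)}$. The arithmetic-geometric mean inequality then gives
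$$H(y+1)-2H(y)+H(y-1)\ge-V(y)H(y). \tag{S3}$$

We now construct a perturbation that does not depend on $\lambda$. Let $z_k=b_k-n_k$ and $T(y)=\sum_k(n_k-|y-z_k|)_+$. Summation by parts shows that $\sum_yT(y)V(y)$ equals the second series in (S2). Hence
$$\Theta(y)=T(y)V(y)+\frac{1\{y\notin J\}}{c(y)}$$
is summable. Choose a left endpoint $y_0=b_{k_0}-2n_{k_0}$ with $\sum_{y\ge y_0}\Theta(y)\le1/16$. Define
$$G(y)=0\quad(y<y_0),\qquad G(y)=1+16\sum_{y'=y_0}^{y}\Theta(y')\le2\quad(y\ge y_0).$$
On each of the intervals contained in $[y_0,\infty)$, set
$$q(z_k\pm l)=\sum_{y=z_k+l}^{b_k-1}G(y),\qquad 0\le l\le n_k,$$
and set $q=0$ elsewhere. Let $F(y)=G(y)+q(y+1)-q(y)$.

Then $0\le q\le2T$ and $0\le F\le4$. Moreover, $F$ vanishes on $J$ and below $y_0$. Therefore $g=F/c$ takes values in $[0,1]$, and
$$qV+F^2/c\le16\,\Theta\,1\{y\ge y_0\}. \tag{S4}$$

Since $c=f\tilde\lambda$, we have ${\rm Po}(y|\lambda)\{\lambda-\tilde\lambda(y)\}=c(y)\{H(y+1)-H(y)\}$. Summing by parts and applying (S3) and (S4), we obtain
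$$\begin{aligned}
{\rm E}_\lambda[(\lambda-\tilde\lambda)g+\tilde\lambda g^2]
&=\sum_yF(y)\{H(y+1)-H(y)\}+\sum_y\frac{H(y)F(y)^2}{c(y)}\\
&\le\sum_yH(y)\Big\{G(y-1)-G(y)+q(y)V(y)+\frac{F(y)^2}{c(y)}\Big\}\\
&\le-H(y_0).
\end{aligned} \tag{S5}$$
The last quantity is negative for every $\lambda>0$.

Now
$$I(\lambda,\tilde\lambda e^{-g})-I(\lambda,\tilde\lambda)=\lambda g+\tilde\lambda(e^{-g}-1)\le(\lambda-\tilde\lambda)g+\tilde\lambda g^2 .$$
Hence $\tilde\lambda e^{-g}$ dominates $\tilde\lambda$.

Under the loss $(d-\lambda)^2/\lambda$, the generalized Bayes estimate at the observation $y+1$ is $\tilde\lambda(y)$. Replace it by $\tilde\lambda(y)-\varepsilon(y+1)g(y)$, where $\varepsilon>0$ satisfies $\varepsilon(y+1)\le\tilde\lambda(y)$ for all $y$. Leave the estimate at zero unchanged. Since ${\rm Po}(y+1|\lambda)/\lambda={\rm Po}(y|\lambda)/(y+1)$, the risk changes by
$${\rm E}_\lambda[2\varepsilon(\lambda-\tilde\lambda)g+\varepsilon^2(y+1)g^2],$$
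which is negative by (S5). $\square$

## S2 Proof of Theorem 1

### Part (i)

This is the usual improvement by a superharmonic function; compare Brown (1971) and Li and Komaki (2022). Rescale so that $t=1$, and suppose that the chain is transient. Let $\mathcal L$ be its generator, and let $\varphi(y)$ be one plus the probability of reaching the origin from $y$. Then $1\le\varphi\le2$, $\mathcal L\varphi=0$ away from the origin, and $\mathcal L\varphi(0)<0$.

Put $d_i(y)=\tilde\lambda_i(y)\varphi(y+e_i)/\varphi(y)$. Suppose that $\tilde\lambda$ has finite risk at $\lambda$, which is true at least for $\lambda=0$. Then ${\rm E}_\lambda\tilde\lambda_i<\infty$. The identity ${\rm E}_\lambda[\lambda_ih(y)]={\rm E}_\lambda[y_ih(y-e_i)]$ of Hudson (1978) gives
$$\begin{aligned}
{\rm E}_\lambda[I(\lambda,d)-I(\lambda,\tilde\lambda)]
&={\rm E}_\lambda\sum_i\Big[\tilde\lambda_i\Big\{\frac{\varphi(y+e_i)}{\varphi(y)}-1\Big\}+y_i\log\frac{\varphi(y-e_i)}{\varphi(y)}\Big]\\
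&\le{\rm E}_\lambda[\mathcal L\varphi/\varphi]<0 .
\end{aligned}$$
Thus $d$ dominates $\tilde\lambda$.

### Part (ii)

Rescale so that $t'=1$ and $t=\rho<1$. Posterior expectations refer to exposure one, at which $\tilde\lambda_i\ge c_0>0$. Fix $\rho<\rho_1<\rho_2<1$. In Steps 1–4, constants depend only on $m,c_0,\rho,\rho_1,\rho_2$.

Let $j$ be a finitely supported function on $\mathbb Z_+^m$. For $z\in[0,\infty)^m$, let $v(z)$ be the average of $j$ over the window
$$W(z)=\{k\in\mathbb Z_+^m:\ |\sqrt{k_i}-\sqrt{\rho z_i}|\le1\text{ for all }i\}.$$
The function $v$ is bounded and has compact support, so $v^2\Pi$ is a finite measure. Let $\mathcal D(v)$ be the integrated risk of $\tilde\lambda$ under $v^2\Pi$ minus the Bayes risk of $v^2\Pi$, both at exposure one. We will prove that
$$\mathcal D(v)\le C\,\mathcal E_\rho(j). \tag{S6}$$

*Step 1: a local variance.* Put $\lambda_i^+=\max(\lambda_i,c_0)$. Let $\bar j(\lambda)$ and $\sigma^2(\lambda)$ be the mean and variance of $j$ under ${\rm Po}(\cdot|\rho\lambda^+)$. We claim that
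$$\int\sigma^2(\lambda)\,\Pi(d\lambda)\le2^m\mathcal E_\rho(j). \tag{S7}$$

Data at exposure $\rho$ arise from data at exposure one by binomial thinning. By the tower property, the posterior means at exposure $\rho$ are also at least $c_0$. That is,
$$(k_i+1)f_\rho(k+e_i)\ge\rho c_0f_\rho(k).$$
For $A\subset\{1,\dots,m\}$, let $k^A$ be $k$ with the coordinates in $A$ set to zero. On the set where $\{i:\lambda_i<c_0\}=A$, we have
$${\rm Po}(k|\rho\lambda^+)\le{\rm Po}(k^A|\rho\lambda)\prod_{i\in A}\frac{(\rho c_0)^{k_i}}{k_i!}.$$
By repeated use of the preceding inequality, the integral of the right side against $\Pi$ is at most $f_\rho(k)$. Summing over $A$ gives
$$\int{\rm Po}(k|\rho\lambda^+)\,\Pi(d\lambda)\le2^mf_\rho(k).$$
The Poisson Poincaré inequality (Boucheron et al., 2013, Chapter 3) states that
$$\sigma^2(\lambda)\le\sum_{k}\sum_i(k_i+1){\rm Po}(k+e_i|\rho\lambda^+)\{j(k+e_i)-j(k)\}^2.$$
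Integrating it proves (S7).

*Step 2: a pointwise bound.* For $k\in W(z)$, the window has at least $C^{-1}\prod_i(1+k_i)^{1/2}$ points. By Jensen's inequality and (S1),
$$\{v(z)-\bar j(\lambda)\}^2\le\sigma^2(\lambda)\max_{k\in W(z)}\frac1{\#W(z)\,{\rm Po}(k|\rho\lambda^+)}
\le C\sigma^2(\lambda)\max_{k\in W(z)}e^{\rho I(k/\rho,\lambda^+)}.$$
We have $r(k/\rho,z)\le C$ on the window, and $I(y,\lambda^+)\le I(y,\lambda)+mc_0$. Apply Lemma S1 to each coordinate, with $1+\varepsilon=\rho_1/\rho$. For all $z,y,\lambda\in[0,\infty)^m$ with $I(y,\lambda)<\infty$, this gives
$$\{v(z)-\bar j(\lambda)\}^2\le C\sigma^2(\lambda)\exp\{\rho_1I(y,\lambda)+Cr(z,y)^6\}. \tag{S8}$$

*Step 3: two posterior draws.* Let $\lambda$ and $\lambda'$ both give positive probability to $y$. Write $r=r(\lambda,y)$, $r'=r(\lambda',y)$ and $\Psi(y,\lambda)=\sigma^2(\lambda)e^{\rho_2I(y,\lambda)}$. We claim that
$$\{v(\lambda)-v(y)\}^2(1+r+r')^6\le C\{\Psi(y,\lambda)+\Psi(y,\lambda')\}. \tag{S9}$$

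Suppose first that $r'\le r^4$. Compare both $v(\lambda)$ and $v(y)$ with $\bar j(\lambda)$, using (S8) with its pair $(z,y)$ equal to $(\lambda,\lambda)$ and to $(y,y)$. The left side of (S9) is at most
$$C\sigma^2(\lambda)e^{\rho_1I(y,\lambda)}(1+r)^{24}.$$
This is at most $C\Psi(y,\lambda)$, because $r^2\le I(y,\lambda)$.

Suppose next that $r'>r^4$. Compare both values with $\bar j(\lambda')$, using (S8) for $\lambda'$ with $z=\lambda$ and with $z=y$. The left side of (S9) is at most
$$C\sigma^2(\lambda')\exp\{\rho_1I(y,\lambda')+C(r')^{3/2}\}(1+r')^6 .$$
This is at most $C\Psi(y,\lambda')$, because $(r')^2\le I(y,\lambda')$. The claim follows.

*Step 4: the Bayes risk difference.* Under $v^2\Pi$, the marginal is $f_1(y){\rm E}[v^2|y]$. Where this is positive, the posterior mean is
$$\tilde\lambda_i^v=\tilde\lambda_i+\frac{{\rm Cov}(v^2,\lambda_i|y)}{{\rm E}[v^2|y]},$$
and the excess posterior loss of $\tilde\lambda$ is $I(\tilde\lambda^v,\tilde\lambda)$.

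Let $\lambda,\lambda',\lambda''$ be independent draws from the posterior under $\Pi$. As in Eaton (1992, 2001), write the covariance as $\frac12{\rm E}[\{v(\lambda)^2-v(\lambda')^2\}(\lambda_i-\lambda_i')|y]$ and apply the Cauchy–Schwarz inequality. Together with (S1), this gives
$$\mathcal D(v)\le\sum_yf_1(y)\sum_i\frac1{\tilde\lambda_i}\,{\rm E}\big[\{v(\lambda)-v(\lambda')\}^2(\lambda_i-\lambda_i')^2\,\big|\,y\big].$$

We have $(\lambda_i-\lambda_i')^2\le C(1+y_i)(1+r+r')^4$. Put $r''=r(\lambda'',y)$. Since $r(\cdot,y)^2$ is convex, $y_i\le2\tilde\lambda_i+2{\rm E}[(r'')^2|y]$. By (A1), therefore,
$$(1+y_i)/\tilde\lambda_i\le C\,{\rm E}[(1+r'')^2|y].$$
Split $v(\lambda)-v(\lambda')$ at $v(y)$, and use $(1+r+r')^4(1+r'')^2\le(1+r+r')^6+(1+r'')^6$. The three draws are exchangeable, so
$$\mathcal D(v)\le C\sum_yf_1(y)\,{\rm E}\big[\{v(\lambda)-v(y)\}^2(1+r+r')^6\,\big|\,y\big].$$
By (S9),
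$$\mathcal D(v)\le C\int\sigma^2(\lambda)\,{\rm E}_\lambda\big[e^{\rho_2I(y,\lambda)}\big]\,\Pi(d\lambda).$$
By (S1), the inner expectation is at most
$$C\prod_i\sum_{y_i\ge0}(1+y_i)^{-1/2}\exp\{-(1-\rho_2)(\sqrt{y_i}-\sqrt{\lambda_i})^2\}.$$
Grouping the terms by the integer part of $\sqrt{y_i}$ shows that this is bounded uniformly in $\lambda$. Now (S7) gives (S6).

*Step 5: admissibility.* We first check that the risks subtracted in $\mathcal D(v)$ are finite. Let $\varepsilon=(1-\rho)/2$. Then
$$\int\prod_i\lambda_i^{y_i}\,e^{-(1-\varepsilon)|\lambda|}\,\Pi(d\lambda)\le f_\rho(0)\,\varepsilon^{-|y|}\prod_iy_i!.$$
The same integral with $\varepsilon=0$ is at least $c^{|y|+1}$ for some $c>0$, because $\Pi$ charges $(0,\infty)^m$. Jensen's inequality for ${\rm E}[e^{\varepsilon|\lambda|}|y]$ gives $|\tilde\lambda(y)|=O((1+|y|)^2)$. With (A1), this shows that the risk of $\tilde\lambda$ is bounded on compact sets.

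We finish by the method of Blyth (1951). Suppose that an estimator $d\ne\tilde\lambda$ has risk no larger than that of $\tilde\lambda$. By convexity of the loss, $(d+\tilde\lambda)/2$ improves on $\tilde\lambda$ by an amount $h(\lambda)\ge0$. By strict convexity, $h>0$ on $(0,\infty)^m$.

Take $j_n$ as in (1) at exposure $\rho$. The corresponding averages $v_n$ tend to one pointwise. Fatou's lemma and (S6) give
$$0<\int h\,d\Pi\le\liminf_n\int hv_n^2\,d\Pi\le\liminf_n\mathcal D(v_n)=0,$$
a contradiction. $\square$

## S3 Proof of Theorem 2

We first take $m=1$ and $t=1$. We may assume that $\omega(y)\le(1+y)^{1/4}$, so that (iii) implies $\tilde\lambda(y)/y\to1$.

The prior will be a sum $\sum_{k\ge1}\Pi_k$, with marginal $f=\sum_kp_k$. Put $b_0=1$. Given $b_{k-1}$, take a large integer $N_k$ and set
$$a_k=16^k\sqrt{b_{k-1}},\qquad s_k=\frac{4^k}{\sqrt{N_k}},\qquad B_k=\frac{N_k}{s_k},\qquad n_k=\lfloor2^{-k}\sqrt{N_k}\rfloor .$$
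Let $e^{-\lambda}\Pi_k(d\lambda)$ be proportional to the law of $(B_k+N_k)Z$, where $Z\sim{\rm Beta}(a_k+1,B_k-a_k-1)$. The beta moments give
$$R_k(y):=\frac{p_k(y+1)}{p_k(y)}=\Big(1+\frac{a_k}{y+1}\Big)\frac{B_k+N_k}{B_k+y}. \tag{S10}$$
Normalize by $p_1(1)=1$ and, for $k\ge2$, by $p_k(b_{k-1})=2^{-k}p_{k-1}(b_{k-1})$. Finally, let $b_k$ be the smallest $y\ge N_k$ with $yp_k(y)\le1/s_k$.

The integers $N_k$ are chosen in turn, always with $N_k>b_{k-1}$, with $B_k>a_k+1$, and with $B_k$ increasing. Below, $o(1)$ and $O(\cdot)$ refer to $N_k\to\infty$ with the earlier choices fixed. Each requirement at stage $k$ holds for all large $N_k$, regardless of the later choices.

*Step 1: one component.* Uniformly for $y\le3N_k$,
$$\log R_k(y)=\log\Big(1+\frac{a_k}{y+1}\Big)+s_k\Big(1-\frac y{N_k}\Big)+O(N_k^{-1}).$$
Summing gives $\log p_k(y)=s_k\{y-y^2/(2N_k)\}+O(\log N_k)$. Hence $b_k=(2+o(1))N_k$. We require that $\omega(3b_k/4)\ge32^{k+1}$.

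On $[N_k,3N_k]$, the increments of $\log\{yp_k(y)\}$ are $s_k(1-y/N_k)+O(N_k^{-1})$. Also $n_ks_k\to2^k$. It follows that
$$(b_k-l)\,p_k(b_k-l)=(1+o(1))\,e^{s_kl}/s_k$$
uniformly for $0\le l\le2n_k$. For large $N_k$, we therefore have
$$\sum_{b_k-n_k<y\le b_k}\frac1{yp_k(y)}\ge\frac12,\qquad a_{k+1}p_{k+1}(b_k)\ge2^{k+1}. \tag{S11}$$

The sum of $1/\{yp_k(y)\}$ over $N_k<y\le3N_k/2$ is $o(1)$. On $3N_k/2<y\le b_k-n_k$, the increments above are at most $-(1/2+o(1))s_k$, so the sum there is at most $(2+o(1))\exp(-2^k)$.

For $y<N_k$, (S10) gives $R_k(y)\ge1+a_k/(y+1)$, that is,
$$\frac{a_k}{(y+1)p_k(y+1)}\le\frac1{p_k(y)}-\frac1{p_k(y+1)}.$$
By telescoping and (S11) at stage $k-1$, the sum over $b_{k-1}<y\le N_k$ is at most $2^{-k}$ for $k\ge2$. Altogether,
$$\sum_{b_{k-1}<y\le b_k-n_k}\frac1{yp_k(y)}\le2^{1-k},\qquad k\ge2. \tag{S12}$$

*Step 2: comparison of the components.* We have $R_{k+1}\ge R_k$ everywhere. For $y\le N_k$, this follows from
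$$R_k(y)\le1+\frac{2a_k+s_k(N_k+1)}{y+1}\le1+\frac{a_{k+1}}{y+1}\le R_{k+1}(y).$$
For $y>N_k$, it follows because $a_{k+1}\ge a_k$, and because $(B+N)/(B+y)$ increases when we raise first $B$ and then $N$.

Thus $p_{k+1}/p_k$ is nondecreasing, and it equals $2^{-k-1}$ at $b_k$. In particular, $\sum_{l>k}p_l\le2^{-k}p_k$ on $[0,b_k]$, so $f$ is finite. Each earlier component decays at least geometrically, while $p_k$ is only polynomially small in $N_k$ on $[b_k-2n_k,b_k]$. For large $N_k$, therefore,
$$p_k\le f\le(1+2^{1-k})p_k\quad\text{on }[b_k-2n_k,b_k]. \tag{S13}$$

We also need two decay bounds. On $[3b_k/4,b_k)$ we have $R_k\le1$ and $R_{k+1}\ge1+a_{k+1}/b_k$. Since $a_{k+1}/b_k=o(1)$,
$$p_{k+1}(y)/f(y)\le e^{-a_{k+1}/8},\qquad y<3b_k/4. \tag{S14}$$
Next,
$$\frac{R_{k+1}(y)}{R_k(y)}\ge\frac{B_k+y}{B_{k+1}+y}\cdot\frac{B_{k+1}+N_{k+1}}{B_k+N_k}.$$
The right side increases in $y$. At $y=b_k$, it is at least $(B_k+b_k)/(B_k+N_k)\ge e^{s_k/2}$. Hence
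$$p_k(y)/f(y)\le2^{k+1}e^{-s_ky/4},\qquad y>2b_k. \tag{S15}$$

*Step 3: the bias.* We have
$$\tilde\lambda(y)-y-1=\sum_k\frac{p_k(y)}{f(y)}(y+1)\{R_k(y)-1\},$$
and (S10) gives
$$(y+1)|R_k(y)-1|\le2a_k+\frac{(y+1)(N_k+y)}{B_k}.$$
Consider the $k$th term of the series in three ranges, with $C$ an absolute constant.

- For $3b_{k-1}/4\le y\le2b_k$, its size is at most $C16^k\sqrt{y+1}$.
- For $1\le y<3b_{k-1}/4$, its size is at most $3a_ke^{-a_k/8}\le C2^{-k}$ when $N_k$ is large, by (S14).
- For $y>2b_k$, its size is at most $2^{-k}$ when $N_k$ is large, by (S15).

Let $K$ be the largest $k$ with $3b_{k-1}/4\le y$. Then $|\tilde\lambda(y)-y|\le C16^K\sqrt{y+1}$, whereas $\omega(y)\ge32^K$ for $K\ge2$. This proves (iii).

It follows that $\log f(y)=o(y)$. Binomial thinning then shows that the marginal is finite at every exposure $t<1$, so $\mathcal T=(0,\infty)$.

*Step 4: recurrence and inadmissibility.* By (S11) and (S13), $\sum_y1/\{yf(y)\}=\infty$. This proves (i).

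The first condition in (S2) follows from (S12). By (S10), the second difference of $\log\{y!\,p_k(y)\}$ is at most $1/y$. With (S13), this gives
$$\log\frac{M(b_k)M(b_k-2n_k)}{M(b_k-n_k)^2}\le\frac{n_k^2}{N_k}+2\log(1+2^{1-k})\le4^{-k}+2^{2-k}.$$
So the second condition in (S2) holds too. Lemma S2 proves (ii) and the last assertion of the theorem.

*Step 5: higher dimensions.* Give the other $m-1$ rates independent proper priors with bounded bias. For example, take (2) with fixed $\beta$ and EH scales, which is tail-robust by Hamura et al. (2019). Improving the first coordinate shows that $\tilde\lambda$ is inadmissible.

For recurrence, write $y=(y_1,y')$ and use the functions $j_n(y_1)(1-|y'|/L_n)_+$, where $j_n$ satisfies (1) in dimension one. Their energy is at most
$$\mathcal E_1(j_n)+L_n^{-1}\sum_{y_1}j_n(y_1)^2f(y_1).$$
This tends to zero if $L_n\to\infty$ fast enough. $\square$

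## S4 Proofs of Theorem 3 and Corollary 2

**Proof of Theorem 3.** Necessity is Theorem 1(i). For sufficiency, choose $\alpha>0$ with $\tilde\lambda_i\le y_i+\alpha$. Put $w_\alpha(y)=\prod_i\Gamma(y_i+\alpha)/y_i!$, which is the marginal of the prior $\prod_i\lambda_i^{\alpha-1}d\lambda$. The bound on $\tilde\lambda_i$ says that $f_1/w_\alpha$ is nonincreasing in each coordinate.

Let ${\rm Bin}(k|y)$ be the product binomial mass function with success probability $1/2$. Then
$$f_{1/2}(k)=\sum_{y\ge k}{\rm Bin}(k|y)f_1(y)\le\frac{f_1(k)}{w_\alpha(k)}\sum_{y\ge k}{\rm Bin}(k|y)w_\alpha(y)=2^{m\alpha}f_1(k).$$
Thus $1/2\in\mathcal T$ and $\mathcal E_{1/2}\le2^{m\alpha}\mathcal E_1$. Recurrence at exposure one gives recurrence at exposure $1/2$, and Theorem 1(ii) applies. $\square$

**Proof of Corollary 2.** (i) Let $F_n=\sum_{|y|=n}f_1(y)$. The total weight in $\mathcal E_1$ of the edges between levels $n$ and $n+1$ is
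$$(n+1)F_{n+1}=\sum_{|y|=n}f_1(y)\{n+S(y)\}.$$
If $S\le1$ outside a finite set, then $F_n$ is bounded. The reciprocals of these weights then have infinite sum, and the Nash-Williams criterion gives recurrence.

If $S\ge1+\varepsilon$ outside a finite set, take $\varphi(y)=(1+|y|)^{-\varepsilon/2}$. A Taylor expansion gives
$$\mathcal L\varphi(y)\le-\{\varepsilon^2/4+o(1)\}\,|y|^{-1-\varepsilon/2}.$$
So $\varphi$ is positive, tends to zero and is superharmonic outside a finite set, which implies transience. Theorem 3 gives both conclusions.

(ii) Conditions (A1) and (A2) hold. The one-dimensional marginal satisfies $f(y+1)/f(y)=\{y+b+o(1)\}/(y+1)$, so $f(y)=y^{b-1+o(1)}$. The prior with marginal $w_\alpha$ has $S\equiv m\alpha$, so by (i) its chain is recurrent exactly when $m\alpha\le1$.

If $mb<1$, then $f_1\le Cw_{1/m}$. If $mb>1$, then $f_1\ge C^{-1}w_\alpha$ for any fixed $\alpha\in(1/m,b)$. Comparing energies and applying Theorem 3 finishes the proof.

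(iii) Choose a compact interval $K=[\beta_1,\beta_0]\subset(0,\infty)$ with positive prior mass. The prior mass of $\{\beta\ge\beta_1\}$ is finite, because $f_1(0)<\infty$ and ${\rm P}(y=0|\beta)$ increases in $\beta$.

Given $\beta$, the density of $\lambda_i$ is $\psi(\beta\lambda_i)/\lambda_i$, where $\psi$ is positive, continuous and bounded. At infinity, $\psi(s)$ is asymptotic to a multiple of $s^{-\gamma}$ for the IG prior, and of $(\log s)^{-1-\gamma}$ for the EH prior (Hamura et al., 2019, Section 3.3). Hence $\psi(\beta\lambda_i)\le C\psi(\beta'\lambda_i)$ for $\lambda_i\ge1$, $\beta>\beta_0$ and $\beta'\in K$.

The range $\lambda_i<1$ contributes at most $1/y_i!$ to ${\rm P}(y_i|\beta)$. The range $1\le\lambda_i\le2$ contributes at least $C^{-1}/y_i!$ to ${\rm P}(y_i|\beta')$. Thus ${\rm P}(y_i|\beta)\le C\,{\rm P}(y_i|\beta')$ for every $y_i$. It follows that ${\rm P}(\beta\le\beta_0|y)$ is bounded away from zero.

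For $\beta\le\beta_0$, both local priors give $[\beta,2\beta]$ at least a fixed fraction of the mass of $[0,\beta]$. Given $y_i=0$ and $\beta$, the prior of $u_i$ is reweighted by $(1+u_i/\beta)^{-\alpha}$. Hence ${\rm P}(u_i\ge\beta\mid y_i=0,\beta)$ is bounded away from zero. Therefore so is
$${\rm E}[\lambda_i|y_i,\beta]\ge{\rm E}[\lambda_i|y_i=0,\beta]=\alpha\,{\rm E}\Big[\frac{u_i}{\beta+u_i}\,\Big|\,y_i=0,\beta\Big].$$
This proves (A1).

Under $\beta^{-a-1}d\beta$, we have $\Pi(sA)=s^a\Pi(A)$ for all $s>0$. The posterior of $|\lambda|$ is then ${\rm Ga}(|y|+a,1)$. So $S\equiv a$, and (i) applies. $\square$

## S5 Proof of Theorem 4

### Part (i)

We follow Section S2, with $t'=1$ and $t=\rho<\rho_1<\rho_2<1$. Now put $r(z,x)=\|z-x\|$ and $I(x,\theta)=\|x-\theta\|^2/2$. For a compactly supported Lipschitz function $j$, let $v(z)$ be its average over the unit ball centered at $z$. Let $\bar j(\theta)$ and $\sigma^2(\theta)$ be its mean and variance under ${\rm N}_m(\theta,I_m/\rho)$.

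The Gaussian Poincaré inequality bounds $\sigma^2(\theta)$ by $\rho^{-1}$ times the mean of $\|\nabla j\|^2$ under the same law. Hence $\int\sigma^2d\Pi\le\rho^{-1}\mathcal E_\rho(j)$.

Jensen's inequality gives
$$\{v(z)-\bar j(\theta)\}^2\le C\sigma^2(\theta)\,e^{\rho(\|z-\theta\|+1)^2/2}
\le C\sigma^2(\theta)\exp\{\rho_1I(x,\theta)+Cr(z,x)^2\}.$$
This implies (S8). Since $r^2=2I$, Step 3 applies unchanged and gives (S9). With two independent posterior draws $\theta,\theta'$, we obtain
$$\begin{aligned}
\mathcal D(v)&=\int f_1(x)\frac{\|{\rm Cov}(v^2,\theta|x)\|^2}{{\rm E}[v^2|x]}\,dx\\
&\le\int f_1(x)\,{\rm E}\big[\{v(\theta)-v(\theta')\}^2\|\theta-\theta'\|^2\,\big|\,x\big]\,dx\\
&\le C\int\sigma^2(\theta)\,{\rm E}_\theta\big[e^{\rho_2I(x,\theta)}\big]\,\Pi(d\theta)\le C\,\mathcal E_\rho(j).
\end{aligned}$$
The last step uses ${\rm E}_\theta[e^{\rho_2I(x,\theta)}]=(1-\rho_2)^{-m/2}$.

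Since $f_\rho(0)<\infty$, we have ${\rm E}[e^{(1-\rho)\|\theta\|^2/4}|x]\le Ce^{C\|x\|^2}$. Jensen's inequality shows that $\tilde\theta$ grows at most linearly, so its risk is bounded on compact sets. Blyth's argument in Step 5 now proves admissibility. The second assertion of (i) follows from the first and Brown's necessity theorem.

### Part (ii)

Take $m=1$, and assume that $\omega(s)\le1+s$. For $k\ge0$, put $D_k=4^{k^2}$ and $n_k=2^k/D_k$. Choose $0=b_0<b_1<\cdots$ with $\ell_k=b_{k+1}-b_k\ge4D_k$ and $\omega(b_k)\ge kD_k$. Define
$$p_k(x)=\frac1{D_k}\exp\Big\{\frac{D_k(x-b_k)(b_{k+1}-x)}{\ell_k}\Big\},\qquad f(x)=\sum_{k\ge0}\{p_k(x)+p_k(-x)\}.$$
Each $p_k$ is a multiple of a normal density with variance $\ell_k/(2D_k)\ge2$. So $f$ is the marginal, at $t=1$, of a countable sum of multiples of normal priors.

Inside $[b_k,b_{k+1}]$, at distance $s$ from the nearer endpoint,
$$D_k^{-1}e^{D_ks/2}\le p_k\le D_k^{-1}e^{D_ks},\qquad |p_k'|\le D_kp_k .$$
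Outside this interval, at distance $s$ from it,
$$p_k=D_k^{-1}e^{-D_ks(1+s/\ell_k)}\le D_k^{-1}e^{-s},\qquad|p_k'|\le e^{-s/2}.$$
Hence $f$ is finite, and $|f'|\le D_kp_k+C\le CD_kf$ on $[b_k,b_{k+1}]$. This gives $|\tilde\theta(x)-x|=o(\omega(|x|))$. The same bounds show that $1/f$ grows at most linearly, and that
$$p_k\le f\le(1+C4^{-k})p_k\quad\text{on }[b_{k+1}-2n_k,b_{k+1}]. \tag{S16}$$

Let $J=\bigcup_k[b_{k+1}-n_k,b_{k+1}]$. By (S16), the integral of $1/f$ over each of these intervals is bounded below by a positive constant. Since $f$ is symmetric, the diffusion is recurrent.

We next bound the integral of $1/f$ over $[0,\infty)\setminus J$. The right half of $[b_k,b_{k+1}]$ contributes at most $2\exp(-2^{k-1})$. On the left half, for $k\ge1$, use $f\ge p_{k-1}\ge e^{-2}/D_{k-1}$ up to distance $(D_{k-1}D_k)^{-1/2}$ from $b_k$, and use $f\ge p_k$ beyond it. This half contributes at most
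$$e^2\sqrt{D_{k-1}/D_k}+2\exp\big(-\tfrac12\sqrt{D_k/D_{k-1}}\big).$$
Both bounds are summable in $k$.

Put $M(x)=f(x)e^{x^2/2}$ and $V=(\log M)''=\tilde\theta'\ge0$. Let $z_k=b_{k+1}-n_k$ and $T(x)=\sum_k(n_k-|x-z_k|)_+$. By (S16) and the concavity of $\log p_k$,
$$\int TV=\sum_k\log\frac{M(z_k+n_k)M(z_k-n_k)}{M(z_k)^2}\le\sum_k(n_k^2+C4^{-k})<\infty .$$
Thus $\Theta=TV+1\{x\notin J\}/f$ is integrable on $[0,\infty)$.

We now repeat the construction of Lemma S2. Choose $x_0=z_{k_0}-n_{k_0}$ with $\int_{x_0}^\infty\Theta\le1/16$. Let $G=0$ below $x_0$, and $G(x)=1+16\int_{x_0}^x\Theta$ for $x\ge x_0$. For $k\ge k_0$ and $0\le s\le n_k$, set
$$q(z_k\pm s)=\int_{z_k+s}^{z_k+n_k}G,$$
and set $q=0$ elsewhere. Then $F=G+q'$ lies in $[0,4]$ and vanishes almost everywhere on $J$, and $0\le q\le2T$. Hence $F^2/f+2qV\le16\,\Theta\,1\{x\ge x_0\}$ almost everywhere.

Let $H$ be the ${\rm N}(\theta,1)$ density divided by $f$. Then $H'=(\theta-\tilde\theta)H$ and $H''=\{(\theta-\tilde\theta)^2-V\}H\ge-VH$. The function $H$ and its derivatives have Gaussian decay, so we may integrate by parts. The risk of $\tilde\theta-F/f$ minus the risk of $\tilde\theta$ is
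$$\begin{aligned}
\int\Big(\frac{HF^2}f+2FH'\Big)dx
&=\int\Big(\frac{HF^2}f-2qH''\Big)dx-2\int H\,dG\\
&\le\int H\Big(\frac{F^2}f+2qV\Big)dx-2\int H\,dG\\
&\le-2H(x_0)<0
\end{aligned}$$
for every $\theta$. So $\tilde\theta$ is inadmissible.

For $m>1$, give the remaining coordinates independent Laplace priors, whose posterior means have bounded bias. The product argument of Section S3, Step 5, gives both recurrence and inadmissibility.

### Part (iii)

The hypothesis is invariant under rescaling, so take $t=1$. If $x\sim{\rm N}_m(\theta,4I_m)$, then $x/2\sim{\rm N}_m(\theta/2,I_m)$. The hypothesis therefore gives
$$2^mf_{1/4}(2x)\le Cf_1(x).$$
Thus $1/4\in\mathcal T$ and $\mathcal E_{1/4}(j(\cdot/2))\le C\,\mathcal E_1(j)$. Recurrence at $t=1$ gives recurrence at $t=1/4$, and part (i) gives admissibility at $t=1$.

Finally, ${\rm N}_m(0,\Sigma/4)\le2^m\,{\rm N}_m(0,\Sigma)$ as measures, for every covariance matrix $\Sigma$. Hence every mixture of centered normal distributions satisfies the hypothesis with $C=2^m$. $\square$
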